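\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\bT}{{\bf T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\hg}{{\hat g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\QED}{\hfill Q.E.D.\medskip}

\begin{document}

\title{Pluriclosed Flow through Contractions of Exceptional Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

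\begin{abstract}
We continue the pluriclosed flow past finite time singularities. Let $X$ be the blow-up of a compact K\"ahler $n$-fold $Y$ at finitely many points. If the Aeppli class of a pluriclosed flow on $X$ reaches the pull-back of a K\"ahler class of $Y$ at time $T$, then the flow contracts the exceptional divisors in the Gromov-Hausdorff sense and restarts on $Y$. The new flow is unique among those obeying bounds of the kind that hold before $T$. When $n=2$, it follows that every pluriclosed metric on a compact K\"ahler surface evolves through finitely many such contractions, until it reaches the minimal model or its volume tends to zero.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\geq 2$. We identify a real $(1,1)$-form $\ii K_{i\bar j}dz^i\wedge d\bar z^j$ with the Hermitian matrix $(K_{i\bar j})$. Thus a Hermitian metric $g$ is identified with its form $\omega$, and for a function $f$ we write $\ddb f$ for the matrix $(\p_i\p_{\bar j}f)$. The metric is {\it pluriclosed} if $\omega$ is $\ddb$-closed. Its torsion and the trace of its torsion are
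$$
\bT_{ij\bar k}=\p_ig_{j\bar k}-\p_jg_{i\bar k},\qquad \theta_i=g^{p\bar q}\bT_{ip\bar q}.
$$
For a $(1,0)$-form $a$ put $(\cP a)_{i\bar j}=\p_{\bar j}a_i+\p_i\overline{a_j}$. This is the $(1,1)$-part of $d(\ii(\bar a-a))$, and $\cP(\p f)=2\ddb\re f$. The {\it pluriclosed flow} of Streets and Tian [ST1] is
\begin{equation}\label{flow}
\frac{\p g}{\p t}=\ddb\log\det g-\cP\theta .
\end{equation}
It is a strictly parabolic system for pluriclosed metrics, and it reduces to the K\"ahler-Ricci flow when $\bT=0$. The {\it Aeppli class} $[\omega]$ is the class of $\omega$ modulo the image of $\cP$. It evolves by $[\omega(t)]=[\omega_0]-tc_1(X)$, where $c_1(X)$ is normalized to be the class of $-\ddb\log\det g$.

Much is known about smooth solutions (cf. [St1], [GJS], [FSV]). Recently Streets [St4] proved the following on every compact K\"ahler manifold. The Aeppli class of a pluriclosed metric contains a K\"ahler form, and the flow exists as long as $[\omega_0]-tc_1(X)$ contains a pluriclosed metric. If $c_1(X)=0$ the flow converges to a Ricci-flat K\"ahler metric, and if $c_1(X)<0$ the normalized flow converges to the K\"ahler-Einstein metric.

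On a surface which is not minimal the flow stops in finite time. The programme of Streets and Tian for the geometrization of complex surfaces ([ST2], [St2]) requires it to blow down exceptional curves and then to go on. For K\"ahler initial metrics this is a theorem of Song and Weinkove [SW1-2]; see [TW] for the Chern-Ricci flow. Those flows reduce to a scalar Monge-Amp\`ere equation, whose comparison principle is used to restart them from singular data. The system (\ref{flow}) has no such reduction, and as far as we know the problem has remained open for it. We solve it here for arbitrary pluriclosed metrics on K\"ahler surfaces, and for blow-ups of points on K\"ahler manifolds of any dimension.

To state the result we need two definitions. A {\it torsion potential} of $g$ on an open set is a $(2,0)$-form $\beta=\frac12\beta_{ij}dz^i\wedge dz^j$ with $\p\beta=0$ and $\p_{\bar k}\beta_{ij}=\bT_{ij\bar k}$. Equivalently, the real form
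\begin{equation}\label{Omega}
\Omega=\omega-\ii\beta+\ii\bar\beta
\end{equation}
is closed. Along a flow, torsion potentials are always understood to evolve by $\p_t\beta=-\p\theta$, which preserves these conditions. On a coordinate ball let $\hg$ be the Euclidean metric and let $V=\sum z^i\p/\p z^i$. For $\Lambda>0$ and $0<\delta\leq1$ consider the bounds
\begin{equation}\label{adm}
|\beta|_g\leq\Lambda,\qquad \Lambda^{-1}\hg\leq g\leq\Lambda|z|^{-2}\hg,\qquad |V|_g^2\leq\Lambda|z|^\delta .
\end{equation}
A change of coordinates fixing the origin alters $V$ by $O(|z|^2)$, so near the origin it affects only $\Lambda$.

Let $Z$ be a finite subset of a compact complex manifold $Y$, and let $g_T$ be a pluriclosed metric on $Y\setminus Z$. A {\it continuation} of $g_T$ is a smooth solution of (\ref{flow}) on $Y\times(T,T')$ which extends smoothly to $(Y\setminus Z)\times[T,T')$ with $g(T)=g_T$. It is {\it admissible} if, on a ball around each point of $Z$ and for $t$ near $T$, it has a torsion potential for which (\ref{adm}) holds with constants independent of $t$.

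We shall prove

\begin{theorem}\label{main}
Let $\pi:X\to Y$ be the blow-up of a compact complex manifold at a finite set $Z$, let $E=\pi^{-1}(Z)$, and let $g(t)$ be the pluriclosed flow on $X$ starting from a pluriclosed metric $\omega_0$. For $T>0$ consider the conditions
\begin{itemize}
\item[(a)] $[\omega_0]-Tc_1(X)=[\pi^*\chi]$ for some K\"ahler form $\chi$ on $Y$;
\item[(b)] $g(t)$ exists on $[0,T)$, it extends to a smooth family of metrics on $(X\setminus E)\times[0,T]$, and the areas of the lines in $E$ tend to $0$ as $t\to T$.
\end{itemize}
Then (a) implies (b). If (b) holds and $g_T$ denotes the limit metric on $Y\setminus Z$, then:
\begin{itemize}
\item[(i)] $g(t)$ satisfies (\ref{adm}) with $\delta=1$ around each point of $Z$, uniformly for $t\leq T$, and the metric completion of $(Y\setminus Z,g_T)$ is a compact metric space $(Y,d_T)$ homeomorphic to $Y$;
\item[(ii)] $g_T$ has a unique maximal admissible continuation $g(t)$ on $Y$;
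\item[(iii)] both $(X,g(t))$ as $t\nearrow T$ and $(Y,g(t))$ as $t\searrow T$ converge to $(Y,d_T)$ in the Gromov-Hausdorff sense.
\end{itemize}
\end{theorem}

On a K\"ahler surface every finite singular time at which the volume does not tend to zero is of type (a). This gives a flow with surgery for all initial data (Theorem \ref{surface}). On non-K\"ahler manifolds we do not verify (b), so there the result is conditional. Uniqueness is claimed only among admissible continuations.

Our view of $|\beta|^2$ as a weight is suggested by an analogy with the work of Chen and Li on Lagrangian mean curvature flow [CL]. In that work an almost calibrating closed form supplies a weight for Huisken's monotonicity formula, and the dissipation of the weight controls the failure of the submanifold to be calibrated. Here the closed form is $\Omega$ and the failure is measured by $\bT$. We use as weights $|\beta|^2$ and the squared norms of suitable $(1,0)$-forms. They restore monotonicity properties of the K\"ahler-Ricci flow which the torsion destroys. A single formula of this kind, Proposition \ref{mono}, yields both the implication (a)$\Rightarrow$(b) and the contraction principle which replaces the comparison principle in (ii).

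Several ingredients are borrowed. The evolution of $|\beta|^2$, and the splitting of the flow into a function and a $(1,0)$-form, are due to Streets [St1]. The quantity $\Psi_0$ in Section 2 is, up to sign and gauge, his generalized scalar curvature [St3], and a similar completion of the square occurs in [JS]. Proposition \ref{away} localizes the existence theorem of [St4] by a barrier familiar from [TZ]. The use of $V$ and the length-area argument on $E$ in Section 3 follow [SW1].

\section{Existence of the limit metric}

We begin with the differential inequalities used throughout the paper. We then recall the local regularity theory, and finally show that (a) implies (b).

\subsection{Monotonicity with weights}

Let $\nabla$ be the Chern connection of $g(t)$, and put $\Delta=g^{p\bar q}\nabla_p\nabla_{\bar q}$ and $\Box=\p_t-\Delta$. A {\it subsolution} is a function with $\Box f\leq0$. A dot denotes $\p_t$. Norms are full contractions with $g(t)$ unless indicated otherwise, and $|\nabla a|$ involves only the $(1,0)$-derivatives of $a$. Repeated lower indices are summed in a unitary frame.

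By [ST1], equation (\ref{flow}) is equivalent to
\begin{equation}\label{SQ}
\dot g=-S+Q,\qquad S_{i\bar j}=R_{p\bar pi\bar j},\qquad Q_{i\bar j}=\bT_{ip\bar q}\overline{\bT_{jp\bar q}},
\end{equation}
where $R$ is the Chern curvature. Write $\dv a=g^{p\bar q}\p_{\bar q}a_p$. Then
\begin{equation}\label{det}
\Box\log\det g=|\bT|^2,\qquad \dv\theta=-\tfrac12|\bT|^2 .
\end{equation}
The first identity is the trace of (\ref{SQ}). For the second, take coordinates with $g_{i\bar j}=\delta_{ij}$ and $\p_ig_{j\bar k}=\frac12\bT_{ij\bar k}$ at a point. There
$\p_{\bar j}\theta_i=\p_{\bar j}\p_ig_{p\bar p}-\p_{\bar j}\p_pg_{i\bar p}-\frac12Q_{i\bar j}$,
and the trace of the second order terms vanishes because $g$ is pluriclosed.

For a time dependent $(1,0)$-form $a$ and a real $(1,1)$-form $K$ define
\begin{align*}
(La)_i&=\dot a_i-g^{p\bar q}\p_{\bar q}(\p_pa_i-\p_ia_p)-\p_i\dv a,\\
(\cD a)_{q\bar p}&=\p_{\bar p}a_q+\overline{\bT_{ip\bar q}}\,a_i,\qquad\quad
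(K\cdot\bT)_i=K_{q\bar p}\bT_{ip\bar q}.
\end{align*}
Note that $L(\p f)=\p\Box f$ for every complex function $f$.

\begin{proposition}\label{mono}
If $Lb=-K\cdot\bT$ along a pluriclosed flow, then
\begin{equation}\label{monof}
\Box|b|^2=\la K,K+\cP b\ra-|K+\cD b|^2-|\nabla b|^2 .
\end{equation}
In particular, if a function $f$ satisfies $\Box f=-\la K,K+\cP b\ra$, then $f+|b|^2$ is a subsolution.
\end{proposition}
\pf Since $\p_ig^{p\bar q}=-\Gamma^p_{ik}g^{k\bar q}$, we have
$$
(Lb)_i=\dot b_i-g^{p\bar q}\left(\p_p\p_{\bar q}b_i-\Gamma^k_{ip}\p_{\bar q}b_k\right)
=\dot b_i-\Delta b_i-\bT_{pi\bar k}\p_{\bar p}b_k .
$$
Commuting derivatives and using (\ref{SQ}),
\begin{align*}
\Delta|b|^2&=2\re\la\Delta b,b\ra+S(b,b)+|\nabla b|^2+|\bar\p b|^2,\\
\p_t|b|^2&=2\re\la\dot b,b\ra+S(b,b)-Q(b,b),
\end{align*}
where $(\bar\p b)_{q\bar p}=\p_{\bar p}b_q$. Let $N=\cD b-\bar\p b$. Then $Q(b,b)=|N|^2$ and $\bT_{pi\bar k}\p_{\bar p}b_k\,\overline{b_i}=-\la\bar\p b,N\ra$. Hence
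$$
\Box|b|^2=2\re\la Lb,b\ra-|\cD b|^2-|\nabla b|^2 .
$$
Finally $\la K\cdot\bT,b\ra=\la K,N\ra$ and $\la K,\cP b\ra=2\re\la K,\bar\p b\ra$. Expanding $|K+\cD b|^2$ gives (\ref{monof}). \QED

\begin{lemma}\label{sub}
Along a pluriclosed flow the following hold.
\begin{itemize}
\item[(1)] $\Box|\beta|^2\leq-|\bT|^2$ for a torsion potential $\beta$.
\item[(2)] $\Box|a|^2\leq-|\nabla a|^2$ for a fixed holomorphic $1$-form $a$.
\item[(3)] $\Box\log\sum_j|W_j|^2\leq|\bT|^2$ for fixed holomorphic vector fields $W_j$, away from their common zeros.
\item[(4)] $\Box\log\tr_g\kappa\leq C\tr_g\kappa$ for a fixed K\"ahler metric $\kappa$ on $X$, where $C$ depends only on $\kappa$.
\end{itemize}
\end{lemma}
\pf From $\p_i\bT_{jp\bar q}+\p_j\bT_{pi\bar q}+\p_p\bT_{ij\bar q}=0$ we get
$$
\dot\beta_{ij}=g^{p\bar q}\left(\p_p\bT_{ij\bar q}+\Gamma^k_{ip}\bT_{jk\bar q}-\Gamma^k_{jp}\bT_{ik\bar q}\right).
$$
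Therefore $\dot\beta_{ij}-\Delta\beta_{ij}=\bT_{pi\bar k}\bT_{kj\bar p}-\bT_{pj\bar k}\bT_{ki\bar p}$, which vanishes on exchanging $p$ and $k$ in the last term. The curvature terms cancel as in the previous proof, and
$\Box|\beta|^2=-|\nabla\beta|^2-|\bT|^2-2Q(\beta,\beta)$. This gives (1). Statement (2) is (\ref{monof}) with $K=0$.

For a holomorphic vector field, $\Box|W|^2=Q(W,W)-|\nabla W|^2$. With $f=\sum|W_j|^2$ we have $|\p f|^2\leq f\sum|\nabla W_j|^2$, and (3) follows from $Q\leq|\bT|^2g$.

For (4) let $w=\tr_g\kappa$. At the center of $\kappa$-normal coordinates, (2) gives $\Box w\leq-\sum|\nabla dz^j|^2+Cw^2$, while $|\p w|^2\leq w\sum|\nabla dz^j|^2$. \QED

\subsection{Local regularity}

\begin{lemma}\label{reg}
Let $g(t)$, $0\leq t<\tau\leq1$, be a smooth pluriclosed flow on a ball $B\subset{\bf C}^n$ with a torsion potential. Suppose that $\Lambda^{-1}\hg\leq g\leq\Lambda\hg$ and $|\beta|\leq\Lambda$. Then on each smaller ball $B'$ the $k$-th spatial derivatives of $g$ are bounded by $Ct^{-k/2}$, with $C=C(k,\Lambda,B,B')$. If moreover $g(0)$ ranges over a bounded subset of $C^\infty(B)$, then all derivatives of $g$ are uniformly bounded on $B'\times[0,\tau)$.
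\end{lemma}
\pf The first assertion is the local estimate of Jordan and Streets ([JS], Theorem 1.1) with a flat background.

For the second, fix $x_0$ in an intermediate ball and let $d=(|x-x_0|^2+n\Lambda t)^{1/2}$, so that $\Box d\geq0$. If $\beta_0$ is the constant form $\beta(x_0,0)$, then $\beta-\beta_0$ is again a torsion potential. By (\ref{det}) and Lemma \ref{sub}, the functions
$$
|a|^2\quad(a\mbox{ a constant unit $1$-form}),\qquad \log\det g+|\beta-\beta_0|^2
$$
are bounded subsolutions. Their initial values are locally uniformly Lipschitz; for $\beta(0)$ this follows from interior estimates for $\bar\p$. By the maximum principle each of them exceeds its value at $(x_0,0)$ by at most $Cd$. This bounds $g$ from below and $\det g$ from above, and so $|g-g(x_0,0)|\leq Cd$.

In coordinates (\ref{SQ}) has the form
$$
\dot g=g^{p\bar q}\p_p\p_{\bar q}g+g^{-1}*g^{-1}*\p g*\bar\p g .
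$$
Regard this as a linear system for $g-g(x_0,0)$ on a parabolic cylinder of size $c\sqrt t$ with top at $(x_0,t)$. After rescaling to unit size its coefficients have bounded derivatives, by the first assertion. Interior estimates then give $|\p g|\leq C$ and $|\dot g|\leq Ct^{-1/2}$. So the system has H\"older continuous leading coefficients and a bounded right hand side up to $t=0$. The local $L^p$ and Schauder estimates for the initial value problem bound all derivatives. \QED

\subsection{Estimates away from the exceptional divisors}

\begin{proposition}\label{away}
In Theorem \ref{main}, (a) implies (b).
\end{proposition}
\pf The manifold $X$ carries a K\"ahler metric $\kappa$; let $\rho=-\ddb\log\det\kappa$. For $t<T$ the class $[\omega_0]-tc_1(X)$ contains the pluriclosed metric $(1-t/T)\omega_0+(t/T)\pi^*\chi$, so the flow exists on $[0,T)$ by [St4]. The area of a line $\ell\subset E$ tends to $\int_\ell\pi^*\chi=0$. It remains to bound $g(t)$ on compact subsets of $X\setminus E$.

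We first introduce potentials. By the $\ddb$-lemma, $g(0)=\chi_0+\cP\eta_0$ with $\chi_0$ closed. Put
$$
\chi_t=\chi_0-t\rho,\qquad u=\log\frac{\det g}{\det\kappa},\qquad \eta'=\eta_0-\int_0^t\theta .
$$
Then $g=\chi_t+\ddb\int_0^tu+\cP\eta'$. Hence $\beta=\p\eta'$ is a global torsion potential, and $L\eta'=-\p\dv\eta'$. Solve $\Box f=\dv\eta'$ with $f(0)=0$, and set $\eta=\eta'+\p f$ and $\varphi=\int_0^tu-2\re f$. Then $\dot\varphi=u-2\re\dv\eta$, and
\begin{equation}\label{phi}
g=\chi_t+\ddb\varphi+\cP\eta,\qquad L\eta=0,\qquad \Box\varphi=u-n+\tr_g\chi_t .
\end{equation}
Next solve $\Box\psi=|\bT|^2$ with $\psi(0)=0$. Since $\psi\geq0$ and $\psi+|\beta|^2$ is a subsolution, both $\psi$ and $|\beta|$ are bounded on $X\times[0,T)$. Set $U=u-\psi$ and $\xi=\theta-\frac12\p\psi$. From $\dot\bT_{ip\bar q}=\p_{\bar q}(\p_p\theta_i-\p_i\theta_p)$ we get $L\theta=-\dot g\cdot\bT-\p\dv\theta$. Together with (\ref{det}) this gives
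\begin{equation}\label{U}
\dot g=-\rho+\ddb U-\cP\xi,\qquad L\xi=-\dot g\cdot\bT,\qquad \Box U=-\tr_g\rho .
\end{equation}
Differentiating the last equations of (\ref{phi}) and (\ref{U}) in $t$, we find
\begin{align*}
\Box\dot U&=-\la\dot g,\ddb U-\rho\ra=-\la\dot g,\dot g+\cP\xi\ra,\\
\Box(\dot\varphi-U)&=\dot u-\la\dot g,\chi_t+\ddb\varphi\ra=\la\dot g,\cP\eta\ra .
\end{align*}
Apply Proposition \ref{mono} with $K=\dot g$ and $b=\xi-c\eta$, where $c$ is a real constant. It shows that
$$
\Psi_c=\dot U+c(\dot\varphi-U)+|\xi-c\eta|^2
$$
is a subsolution, and hence is bounded above. Taking $c=0$ and integrating in time gives $U\leq C$. Taking $c=1/s$ then gives
\begin{equation}\label{upper}
u\leq C,\qquad \varphi+sU\leq C(s)\qquad\mbox{on }X\times[0,T),\mbox{ for each }s>0 .
\end{equation}

By (a) and the $\ddb$-lemma, $\chi_T-\pi^*\chi$ is $\ddb$-exact. Also $[\pi^*\chi]-\epsilon[E]$ is a K\"ahler class for small $\epsilon>0$. So there is a smooth function $\sigma\leq0$ on $X\setminus E$, tending to $-\infty$ along $E$, with $\chi_T+\ddb\sigma\geq2\epsilon_0\kappa$ for some $\epsilon_0>0$. Fix $0<s<T$ so small that $\chi_t+\ddb\sigma\geq\epsilon_0\kappa$ for $T\leq t\leq T+s$.

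Let $w=\tr_g\kappa$ and $v=\varphi+sU-\sigma$. The arithmetic-geometric mean inequality gives $u\geq-n\log(w/n)$. Thus for $T-s\leq t<T$,
$$
\Box v=u-n+\tr_g(\chi_{t+s}+\ddb\sigma)\geq\frac{\epsilon_0}{2}w-C .
$$
By Lemma \ref{sub}(4), $\Box(\log w-Av)\leq C$ for a large constant $A$. Since $\log w-Av$ tends to $-\infty$ along $E$, the maximum principle bounds it from above. Now (\ref{upper}) gives
$$
\log\tr_g\kappa\leq C-A\sigma .
$$
As $u\leq C$, the metrics $g(t)$ are uniformly equivalent to $\kappa$ on compact subsets of $X\setminus E$. Since $|\beta|$ is bounded, Lemma \ref{reg} bounds all derivatives there, and (b) follows. \QED

\section{Contraction of the exceptional divisors}

From now until the end of Section 5 we assume only (b). In this section we prove (i) and the first half of (iii).

Choose disjoint coordinate charts centered at the points of $Z$, each containing the closure of $B=B_3$, where $B_r=\{|z|<r\}$. We argue in one chart at a time, and $Y\setminus B_r$ means that a ball is removed in every chart. Let $\tilde B=\pi^{-1}(B)$, let $E_0\cong{\bf P}^{n-1}$ be the divisor over the origin, and let $g_{FS}$ be its Fubini-Study metric.

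\begin{proposition}\label{near}
The flow has a torsion potential on $\tilde B$, and on $(B\setminus\{0\})\times[0,T]$
\begin{equation}\label{three}
|\beta|\leq C,\qquad g\geq C^{-1}\hg,\qquad |V|^2\tr_\hg g\leq C .
\end{equation}
Consequently (\ref{adm}) holds with $\delta=1$, and $g(t)|_{E_0}\leq Cg_{FS}$ for $t<T$.
\end{proposition}
\pf The blow-up of a ball at its center has $H^{2,1}_{\bar\p}=0$. Indeed, the ball is Stein, so this follows from the theorem on formal functions and the vanishing of $H^{2,1}({\bf P}^{n-1},{\mathcal O}(k))$ and $H^{1,1}({\bf P}^{n-1},{\mathcal O}(k+1))$ for $k\geq0$. Thus at $t=0$ we can solve $\p_{\bar k}\beta_{ij}=\bT_{ij\bar k}$ over a slightly larger ball. The form $\p\beta$ is closed and holomorphic. By the Hartogs theorem and the Poincar\'e lemma it is the differential of a holomorphic $2$-form, which we subtract from $\beta$. We then evolve $\beta$ by $\dot\beta=-\p\theta$. By (b), $g$, $g^{-1}$ and $\beta$ are bounded on $\p B\times[0,T]$.

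The first two bounds in (\ref{three}) follow from the maximum principle for $|\beta|^2$ and $|\pi^*dz^j|^2$ on $\tilde B$. The lift of $V$ vanishes along $E_0$, and the lift of $\p/\p z^j$ has a simple pole there. So $V\otimes\p/\p z^j$ is holomorphic on $\tilde B$, and $F=|V|^2\tr_\hg g$ is smooth on $\tilde B\times[0,T)$. By Lemma \ref{sub}, $\log F+2|\beta|^2$ is a subsolution off $E_0$, and by continuity it is one wherever $F>0$. This gives the third bound.

Now $C^{-1}|z|^2\leq|V|^2\leq|z|^2\tr_\hg g$. Hence $|z|^2\tr_\hg g\leq C$ and $|V|^4\leq C|z|^2$. In particular the fields $z^i\p/\p z^j$ have bounded length. Their lifts span the tangent bundle of $E_0$, which gives the last claim. \QED

Let $m_\mu(z)=\mu z$ for $0\leq\mu\leq1$. For the closed form $\Omega$ of (\ref{Omega}) set
\begin{equation}\label{radial}
I(\Omega)=\int_0^1m_\mu^*(\iota_{V+\bar V}\Omega)\,\frac{d\mu}{\mu}.
\end{equation}
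Whenever $|\beta|$ is bounded we have
\begin{equation}\label{iota}
|\iota_{V+\bar V}\Omega|_\hg\leq C|V|(\tr_\hg g)^{1/2}.
\end{equation}

\begin{lemma}\label{prim}
There is a bounded real $1$-form $A$ on $B$, smooth outside $B_{1/2}$, with $dA=\Omega(T)$ in the sense of distributions. In particular, for $r\leq1$,
\begin{equation}\label{mass}
\int_{B_r}\tr_\hg g_T\,d{\rm vol}_\hg\leq Cr^{2n-1}.
\end{equation}
\end{lemma}
\pf The maps $m_\mu$ lift to a smooth homotopy from the projection $p:\tilde B\to E_0$ to the identity. So for $t<T$,
$$
\Omega(t)=dI(\Omega(t))+p^*(\Omega(t)|_{E_0}).
$$
Since $\Omega(t)|_{E_0}$ is closed, all lines in $E_0$ have the same area $a(t)$, and the integral of $\tr_{g_{FS}}(g(t)|_{E_0})$ over $E_0$ is a fixed multiple of $a(t)$. We have $a(t)\to0$ and $|\beta|\leq C$. Therefore $\Omega(t)|_{E_0}\to0$ in $L^1$.

By (\ref{three}) and (\ref{iota}) the integrand of (\ref{radial}) is uniformly bounded. Thus $I(\Omega(t))$ converges locally uniformly on $B\setminus\{0\}$ to a bounded continuous form $A_1$, and $dA_1=\Omega(T)$ there. This identity holds across the origin, because $A_1$ is bounded and $\Omega(T)=O(|z|^{-2})$ is integrable.

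The shell $\{|z|>1/4\}$ has no cohomology in degrees one and two. On it we may write $A_1=A_2+df$, with $A_2$ smooth and $f\in C^1$. Take $A=A_1-d(\zeta_0f)$, where $\zeta_0$ is smooth, vanishes on $B_{1/3}$ and equals $1$ outside $B_{1/2}$. To get (\ref{mass}), multiply the trace of $dA$ by a cut-off function supported in $B_{2r}$ and integrate by parts. \QED

\begin{theorem}\label{GH}
The completion of $(Y\setminus Z,g_T)$ is a metric space $(Y,d_T)$ homeomorphic to $Y$. It is the Gromov-Hausdorff limit of $(X,g(t))$ as $t\nearrow T$.
\end{theorem}
\pf Let $d_T$ be the length metric of $g_T$ on $Y\setminus Z$. Since $|V|^2\leq C|z|$, a radial segment in $B_r$ has $g(t)$-length at most $Cr^{1/2}$ for every $t\leq T$.

Let $|z|=|z'|=r'$ be small and let $0<\epsilon<1/2$. For $|y|\leq\epsilon r'$ the bound $g_T\leq C|z|^{-2}\hg$ gives $d_T(z,z+y)+d_T(z',z'+y)\leq C\epsilon$. For almost every such $y$ the straight segment from $z+y$ to $z'+y$ misses the origin. By Fubini's theorem, the Cauchy-Schwarz inequality and (\ref{mass}), its $g_T$-length has average at most $Cr'(\epsilon^{-2n}/r')^{1/2}$. Hence
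$$
d_T(z,z')\leq C\epsilon+C\epsilon^{-n}\sqrt{r'} .
$$
Given two points of $B_r\setminus\{0\}$, move them radially to the sphere of radius $r'$, and let $r'\to0$ and then $\epsilon\to0$. This shows that $B_r\setminus\{0\}$ has $d_T$-diameter at most $Cr^{1/2}$. On the other hand $g_T$ dominates a smooth metric on $Y$. So the completion adds exactly the points of $Z$, and it has the topology of $Y$.

Next we show that the $g(t)$-diameter of $E_0$ tends to $0$. Two points of $E_0$ lie on a line. Join them by a minimizing $g_{FS}$-geodesic in this line, and move the geodesic by the rotations of the line which are $\epsilon$-close to the identity. The average $g(t)$-length of the resulting arcs is at most $C(\epsilon)a(t)^{1/2}$. Their end points lie within $g(t)$-distance $C\epsilon$ of the given points, since $g(t)|_{E_0}\leq Cg_{FS}$. This proves the claim. It follows that $\pi^{-1}(B_r)$ has $g(t)$-diameter at most $Cr^{1/2}+o(1)$ as $t\to T$.

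For fixed $r$, $g(t)\to g_T$ uniformly on $Y\setminus B_r$. In particular the diameters of $(X,g(t))$ are bounded. Take a nearly minimizing curve for one of the two metrics. For each ball $\overline{B_r}$ in turn, replace the part between the first entry and the last exit by a curve which is short for the other metric. We obtain
$$
\limsup_{t\to T}\ \sup_{x,x'\in X}\left|d_{g(t)}(x,x')-d_T(\pi x,\pi x')\right|\leq Cr^{1/2}.
$$
Since $\pi$ is onto and $r$ is arbitrary, the theorem follows. \QED

\section{Continuation of the flow}

We construct the flow on $Y$ by approximating $g_T$. The estimates are stated for families of initial metrics, since the proof of uniqueness needs them in that form.

Fix a Hermitian metric $\kappa$ on $Y$. Fix also a cut-off function $\zeta$ which, in each chart, is supported in $B_2$ and equals $1$ near $\overline{B_1}$. We call a family of smooth pluriclosed metrics on $Y$ {\it controlled} if the metrics and their inverses are bounded in $C^\infty_{loc}(Y\setminus Z)$, and if they have torsion potentials on the balls $B$ satisfying (\ref{adm}) with common constants.

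\begin{proposition}\label{uniform}
For a controlled family there is $t_0>0$ such that the flows starting from its members exist on $[0,t_0]$, and all their time slices again form a controlled family. These flows have uniformly bounded derivatives of every order on compact subsets of $(Y\times[0,t_0])\setminus(Z\times\{0\})$.
\end{proposition}
\pf Let $M$ be a large constant to be chosen. For a member of the family, let $t_M\leq1$ be the supremum of the times up to which the flow exists and satisfies
\begin{equation}\label{boot}
M^{-1}\kappa\leq g\leq M\kappa,\qquad\Big|\int_0^t\p\theta\Big|_\kappa\leq M\qquad\mbox{on }Y\setminus B_1 .
\end{equation}
Cover $Y\setminus B_2$ by finitely many small balls whose doubles avoid $B_1$. On the doubles the initial metrics have uniformly bounded torsion potentials, by the Dolbeault and Poincar\'e lemmas. These potentials stay bounded while (\ref{boot}) holds. Lemma \ref{reg} therefore gives $|\dot g|+|\p\theta|\leq C(M)$ on $Y\setminus B_2$. So there is $t_0(M)\in(0,1)$ such that, for $t<\min(t_M,t_0(M))$,
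\begin{equation}\label{outer}
\tfrac12g(0)\leq g(t)\leq2g(0),\qquad\Big|\int_0^t\p\theta\Big|_\kappa\leq1\qquad\mbox{on }Y\setminus B_2 .
\end{equation}

Now work on $B_2$. By Lemma \ref{sub} the functions
$$
|\beta|^2,\qquad\tr_g\hg,\qquad\log(|z|^2\tr_\hg g)+|\beta|^2,
$$
$$
\log|V|^2+\frac\delta2\log\tr_\hg g+\Big(1+\frac\delta2\Big)|\beta|^2
$$
are subsolutions. For the last two this holds away from the origin, where they tend to $-\infty$; note that $|z|^2\tr_\hg g=\sum_{i,j}|z^i\p/\p z^j|^2$. By (\ref{adm}) and (\ref{outer}) all four are bounded above on the parabolic boundary, independently of $M$. Using $|V|^2\leq|z|^2\tr_\hg g$, we conclude that (\ref{adm}) holds for $t<\min(t_M,t_0(M))$, with exponent $\delta'=2\delta/(2+\delta)$ and a constant $\Lambda'$ independent of $M$.

Together with (\ref{outer}), this proves (\ref{boot}) with a constant $M_0$ independent of $M$. Choose $M=2M_0$. The subsolution $\log\tr_\hg g+|\beta|^2$ also bounds $g$ from above on all of $B_2$, by a constant which depends on the member of the family. If $t_M<t_0(M)$, Lemma \ref{reg} would extend the flow beyond $t_M$ with (\ref{boot}) still valid. Hence $t_M\geq t_0(M)$. Take $t_0<t_0(M)$. Lemma \ref{reg} gives the derivative bounds on compact subsets of $(Y\setminus Z)\times[0,t_0]$.

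It remains to bound $g$ near the origin for $t>0$, uniformly in the family. Let $\gamma=\delta'/4$ and $y=|z|^{2\gamma}$. Then $V(y)=\gamma y$ and $|V|^2\leq\Lambda'y^2$, so
$$
|\p y|^2\geq c_0:=\gamma^2/\Lambda' .
$$
Since $\log y$ is plurisubharmonic, $\Delta y\geq|\p y|^2/y$. Therefore, for $z\neq0$,
$$
\Box\log(y+t^2)\leq\frac{1}{y+t^2}\left(2t-\frac{c_0t^2}{y(y+t^2)}\right).
$$
Decrease $t_0$ so that $t_0\leq c_0/4$. The right hand side is at most $2$ where $y\geq t$. It is nonpositive where $y\leq t$, since there $y(y+t^2)\leq2t^2$. Hence
$$
\log\tr_\hg g+|\beta|^2+\frac1\gamma\left(\log(y+t^2)-2t\right)
$$
is a subsolution for $z\neq0$. It is uniformly bounded above at $t=0$ and on $\p B_2$, and it tends to $-\infty$ at $(z,t)=(0,0)$. For $t>0$ it has no local maximum at $z=0$, because $2\gamma<1$ and the first two terms are smooth. Consequently
$$
\tr_\hg g\leq C\left(|z|^{2\gamma}+t^2\right)^{-1/\gamma}.
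$$
One more application of Lemma \ref{reg} finishes the proof. \QED

\begin{lemma}\label{approx}
There is a controlled family $g^\epsilon$ which converges to $g_T$ in $C^\infty_{loc}(Y\setminus Z)$ as $\epsilon\to0$.
\end{lemma}
\pf Let $\varrho_\epsilon\geq0$ be a standard mollifier supported in $B_\epsilon$, let $A$ be as in Lemma \ref{prim}, and put
$$
\Omega^\epsilon=d\big(\zeta\,(A*\varrho_\epsilon)+(1-\zeta)A\big).
$$
This is a smooth closed form on $B$. It equals $\Omega(T)$ outside $B_2$ and $\Omega(T)*\varrho_\epsilon$ on $B_1$, and it converges smoothly to $\Omega(T)$ away from the origin. Define $g^\epsilon$ and $\beta^\epsilon$ from $\Omega^\epsilon$ by (\ref{Omega}), and extend $g^\epsilon$ by $g_T$. We need only check (\ref{adm}) on $B_1$.

Averaging preserves the bound $g\geq C^{-1}\hg$. By the Cauchy-Schwarz inequality it also preserves $|\beta(v,v')|\leq C|v|_g|v'|_g$ for constant vectors $v,v'$. Since $A$ is bounded, $g^\epsilon\leq C\epsilon^{-1}\hg$. For $|z|\geq2\epsilon$, averaging gives $g^\epsilon\leq C|z|^{-2}\hg$. So this last bound holds on all of $B_1$.

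Finally, writing $z=(z-x)+x$ in the convolution and using $|V|^2_{g_T}\leq C|z|$, we get
$$
|V|^2_{g^\epsilon}(z)\leq C(|z|+\epsilon)+2\epsilon^2\tr_\hg g^\epsilon\leq C(|z|+\epsilon).
$$
For $|z|\leq\epsilon$ we use instead $|V|^2_{g^\epsilon}\leq C|z|^2/\epsilon$. In both cases $|V|^2_{g^\epsilon}\leq C|z|$. \QED

\begin{theorem}\label{exist}
The metric $g_T$ has an admissible continuation. Every admissible continuation converges to $(Y,d_T)$ in the Gromov-Hausdorff sense as $t\searrow T$.
\end{theorem}
\pf Start the flow from $g^\epsilon$ at time $T$. By Proposition \ref{uniform} a subsequence converges smoothly on compact subsets of $(Y\times[T,T+t_0])\setminus(Z\times\{T\})$. The torsion potentials are bounded and satisfy $\p_{\bar k}\beta_{ij}=\bT_{ij\bar k}$ and $\dot\beta=-\p\theta$, so a subsequence of them converges smoothly too. The bounds (\ref{adm}) pass to the limit, which is therefore an admissible continuation.

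For any admissible continuation, radial segments show that $B_r$ has $g(t)$-diameter at most $Cr^{\delta/2}$. The last paragraph of the proof of Theorem \ref{GH} now gives the convergence. \QED

\section{Uniqueness of the continuation}

Proposition \ref{mono} has a second consequence. If a variation $\cP b$ of a pluriclosed metric is measured by $\max|b|$, then the flow does not increase its size.

\begin{proposition}\label{contr}
Let $g_\lambda(t)$, $0\leq t\leq t_0$, be a smooth one-parameter family of pluriclosed flows on a compact manifold. Fix $\lambda$ and let $K=\p_\lambda g_\lambda$. If $K(0)=-\cP b_0$, then $K(t)=-\cP b(t)$ for a $(1,0)$-form $b(t)$ with
$$
\max|b(t)|_{g_\lambda(t)}\leq\max|b_0|_{g_\lambda(0)} .
$$
\end{proposition}
\pf Differentiating (\ref{flow}) in $\lambda$ gives $\dot K=\ddb\tr_gK-\cP\theta'$, where
$$
\theta'_i=g^{p\bar q}(\p_iK_{p\bar q}-\p_pK_{i\bar q})-(K\cdot\bT)_i .
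$$
Put $a=b_0+\int_0^t(\theta'-\frac12\p\tr_gK)$. Then $K=-\cP a$, so
$$
\p_iK_{p\bar q}-\p_pK_{i\bar q}=\p_{\bar q}(\p_pa_i-\p_ia_p),\qquad\tr_gK=-2\re\dv a .
$$
It follows that $La=-K\cdot\bT-\ii\p(\im\dv a)$. Let $f$ be the real solution of $\Box f=\im\dv a$ with $f(0)=0$, and set $b=a+\ii\p f$. Then $K+\cP b=0$ and $Lb=-K\cdot\bT$. By (\ref{monof}), $|b|^2$ is a subsolution. \QED

\begin{theorem}\label{unique}
Two admissible continuations $g^1,g^2$ of $g_T$ agree on their common interval of existence.
\end{theorem}
\pf After shrinking and rescaling the charts, we may assume that both satisfy (\ref{adm}) near $\overline B$ with the same constants. Their torsion potentials extend smoothly to $t=T$ away from the origin. The form $\beta^1(T)-\beta^2(T)$ is closed and holomorphic, so it extends across the origin. Add it to $\beta^2$; this keeps $|\beta^2|$ bounded, because $g^2\geq\Lambda^{-1}\hg$. Thus we may assume that $\Omega^1(T)=\Omega^2(T)$.

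We first write $g^1-g^2=\cP b$ with $b$ small. For $t>T$ let $A^{in}=I(\Omega^1)-I(\Omega^2)$. This form is smooth on $B$ and $dA^{in}=\Omega^1-\Omega^2$. By (\ref{adm}) and (\ref{iota}), the integrands in (\ref{radial}) are bounded by $C(\mu|z|)^{\delta/2-1}$. Hence $|A^{in}|_\hg\leq C|z|^{\delta/2-1}$, and $A^{in}\to0$ locally uniformly on $B\setminus\{0\}$ as $t\searrow T$.

On $Y\setminus Z$ let
$$
a=\int_T^t\Big(\frac12\p\log\frac{\det g^1}{\det g^2}-\theta^1+\theta^2\Big),\qquad A^{out}=\ii(\bar a-a).
$$
Then $\cP a=g^1-g^2$, and $A^{out}\to0$ in $C^\infty_{loc}(Y\setminus Z)$. On $B\setminus\{0\}$ we also have $\p a=\beta^1-\beta^2$, so $dA^{out}=dA^{in}$. This set is simply connected, so $A^{in}-A^{out}=df$ there. After normalizing the constant, $f\to0$ in $C^1(\overline{B_2}\setminus B_1)$.

The real form $A^{out}+d(\zeta f)$ equals $A^{in}$ on $B_1\setminus\{0\}$, and hence extends smoothly to $Y$. Write it as $\ii(\bar b-b)$. Then $\cP b=g^1-g^2$. Put $\gamma=\delta/4$. The estimates above show that at time $T+s$,
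\begin{equation}\label{small}
|b|_\hg\leq\nu|z|^{\gamma-1}\ \mbox{ on }B_1,\qquad|b|_\kappa\leq\nu\ \mbox{ on }Y\setminus B_1,
\end{equation}
where $\nu=\nu(s)>0$ tends to $0$ with $s$.

This does not yet make $b$ small with respect to $g^1$ or $g^2$. We therefore add a small, nearly conical, closed form to both metrics. Let $r_\epsilon=(|z|^2+\epsilon^2)^{1/2}$ and $h=\ddb(\zeta r_\epsilon^{2\gamma})$. On $B_1$,
\begin{equation}\label{cone}
\gamma^2r_\epsilon^{2\gamma-2}\hg\leq h\leq\gamma r_\epsilon^{2\gamma-2}\hg,\qquad|\p r_\epsilon^{2\gamma}|_h\leq C .
\end{equation}
Since $b$ is bounded for each fixed $s$, (\ref{small}) allows us to choose $\epsilon=\epsilon(s)\leq1$ with $|b|^2_\hg\leq2\nu^2r_\epsilon^{2\gamma-2}$ on $B_1$. Then $|b|_h\leq C\nu$ on $B_1$.

At time $T+s$, join $g^1$ to $g^2$ by the three straight segments
$$
g^1\ \longrightarrow\ g^1+\nu h\ \longrightarrow\ g^2+\nu h\ \longrightarrow\ g^2 .
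$$
For small $s$ all the metrics on these paths belong to one controlled family. Indeed, $h$ is closed and is bounded in $C^\infty_{loc}(Y\setminus Z)$. On $B_1$ it is positive and satisfies $h\leq|z|^{-2}\hg$ and $|V|_h^2\leq|z|^{2\gamma}$. Convex combinations preserve (\ref{adm}) up to a dimensional constant, as in Lemma \ref{approx}.

The velocity of the segment $g^k+\lambda h$, $0<\lambda\leq\nu$, is $\cP(\frac12\p(\zeta r_\epsilon^{2\gamma}))$. By (\ref{cone}) the $(1,0)$-form in this expression has norm at most $C\lambda^{-1/2}$ with respect to $g^k+\lambda h$. The velocity of the middle segment is $-\cP b$. The metrics there dominate $\nu h$ on $B_1$, so $|b|\leq C\nu^{1/2}$ on $Y$. The integral of these norms along the whole path is at most $C\nu^{1/2}$.

Now flow every metric on the path. By Proposition \ref{uniform} the flows exist for a time $t_0$ independent of $s$, and they are uniformly equivalent to $\kappa$ on compact subsets of $Y\setminus Z$. They depend smoothly on the parameter along each segment, since (\ref{flow}) is strictly parabolic. Let $\Theta$ be an $(n-1,n-1)$-form with compact support in $Y\setminus Z$. Proposition \ref{contr} and Stokes' theorem give
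$$
\Big|\int_Y\big(\omega^1(T+s+t)-\omega^2(T+s+t)\big)\wedge\Theta\Big|\leq C(\Theta)\,\nu(s)^{1/2}
$$
for all $t\leq t_0$ at which both sides are defined. Letting $s\to0$, we find that $g^1=g^2$ for a short time after $T$. Uniqueness for smooth initial data completes the proof. \QED

Theorem \ref{main} now follows from Propositions \ref{away} and \ref{near} and Theorems \ref{GH}, \ref{exist} and \ref{unique}.

\section{Flow with surgery in dimension 2}

On a K\"ahler surface no assumption on the Aeppli class is needed. By a {\it pluriclosed flow with surgery} we mean a finite sequence of maximal flows on manifolds $X_0,X_1,\dots,X_m$, each obtained from the preceding one as in Theorem \ref{main}.

\begin{theorem}\label{surface}
Every pluriclosed metric on a compact K\"ahler surface $X$ is the initial metric of a unique pluriclosed flow with surgery which cannot be prolonged. If $X$ has nonnegative Kodaira dimension, then $X_m$ is the minimal model of $X$ and the last flow exists for all later time. Otherwise the last flow ends at a finite time, at which its volume tends to zero.
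\end{theorem}
\pf By the $\ddb$-lemma we identify Aeppli classes with elements of $H^{1,1}(X,{\bf R})$. By [St4] the class $\alpha_0=[\omega_0]$ is K\"ahler, and the flow exists exactly as long as $\alpha_t=\alpha_0-tc_1(X)$ is K\"ahler. The maximal time $T$ is thus infinite if and only if $K_X$ is nef. Suppose that $T<\infty$. Then $\alpha_T$ is nef and not K\"ahler.

Assume first that $\alpha_T^2=0$. For the global closed form $\Omega$ given by $\beta=\p\eta'$ in the proof of Proposition \ref{away},
$$
\int_X\omega(t)^2\leq\int_X\left(\omega(t)^2+2\beta\wedge\bar\beta\right)=\int_X\Omega^2=\alpha_t^2\to0 .
$$
This case cannot occur if a positive multiple of $K_X$ has a nonzero section, for then $\alpha_T^2\geq\alpha_T\cdot\alpha_0\geq\alpha_0^2>0$.

Assume next that $\alpha_T^2>0$. We argue as for the K\"ahler-Ricci flow [SW1], using the criterion of Buchdahl and Lamari ([B], [L]): a real $(1,1)$-class on a compact K\"ahler surface is K\"ahler if it has positive square and pairs positively with every curve and with some K\"ahler class. By the Hodge index theorem $\alpha_T\cdot\alpha_0>0$, so there are irreducible curves $C$ with $\alpha_T\cdot C=0$.

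Such a curve has $K_X\cdot C<0$, since $\alpha_0\cdot C>0$. It has $C^2<0$ by the Hodge index theorem. Hence it is a $(-1)$-curve. Two distinct ones satisfy $(C+C')^2<0$, so they are disjoint, and there are only finitely many. Let $\pi:X\to Y$ blow them all down. Then $Y$ is a K\"ahler surface and $\alpha_T=\pi^*\alpha'$. The class $\alpha'$ has positive square and is positive on all curves. It pairs nonnegatively, and hence positively, with K\"ahler classes. So $\alpha'$ is K\"ahler and (a) holds.

Theorem \ref{main} continues the flow on $Y$ in a unique way, and we repeat the argument there. Each surgery lowers the second Betti number, so the process ends. Finally, a compact K\"ahler surface has nef canonical bundle exactly when it is minimal and has nonnegative Kodaira dimension. This gives the stated alternative. \QED

Applying the convergence theorems of [St4] to the last flow, we obtain

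\begin{corollary}
Let $X$ be a compact K\"ahler surface with an arbitrary pluriclosed metric. If $X$ has Kodaira dimension zero, the pluriclosed flow with surgery converges to a Ricci-flat K\"ahler metric on the minimal model of $X$. If the minimal model has ample canonical bundle, the normalized flow converges to its K\"ahler-Einstein metric.
\end{corollary}

\vspace{.2in}
\begin{center}
{\large\bf REFERENCES}
\end{center}
\footnotesize
\begin{description}
\item[{[B]}] N. Buchdahl, On compact K\"ahler surfaces, Ann. Inst. Fourier {\bf 49} (1999), 287-302.
\item[{[CL]}] J. Chen and J. Li, Singularity of mean curvature flow of Lagrangian submanifolds, Invent. Math. {\bf 156} (2004), 25-51.
\item[{[FSV]}] E. Fusi, J. Stanfield and L. Vezzoni, Long-time existence of the pluriclosed flow on some fibrations, arXiv:2606.23540.
\item[{[GJS]}] M. Garcia-Fernandez, J. Jordan and J. Streets, Non-K\"ahler Calabi-Yau geometry and pluriclosed flow, J. Math. Pures Appl. {\bf 177} (2023), 329-367.
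\item[{[JS]}] J. Jordan and J. Streets, On a Calabi-type estimate for pluriclosed flow, Adv. Math. {\bf 366} (2020), 107097.
\item[{[L]}] A. Lamari, Le c\^one k\"ahl\'erien d'une surface, J. Math. Pures Appl. {\bf 78} (1999), 249-263.
\item[{[SW1]}] J. Song and B. Weinkove, Contracting exceptional divisors by the K\"ahler-Ricci flow, Duke Math. J. {\bf 162} (2013), 367-415.
\item[{[SW2]}] J. Song and B. Weinkove, Contracting exceptional divisors by the K\"ahler-Ricci flow II, Proc. London Math. Soc. {\bf 108} (2014), 1529-1561.
\item[{[St1]}] J. Streets, Pluriclosed flow, Born-Infeld geometry, and rigidity results for generalized K\"ahler manifolds, Comm. Partial Differential Equations {\bf 41} (2016), 318-374.
\item[{[St2]}] J. Streets, Pluriclosed flow and the geometrization of complex surfaces, arXiv:1808.09490.
\item[{[St3]}] J. Streets, Scalar curvature, entropy, and generalized Ricci flow, Int. Math. Res. Not. (2023).
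\item[{[St4]}] J. Streets, Pluriclosed flow on K\"ahler manifolds, arXiv:2611.11614.
\item[{[ST1]}] J. Streets and G. Tian, A parabolic flow of pluriclosed metrics, Int. Math. Res. Not. (2010), 3101-3133.
\item[{[ST2]}] J. Streets and G. Tian, Regularity results for pluriclosed flow, Geom. Topol. {\bf 17} (2013), 2389-2429.
\item[{[TZ]}] G. Tian and Z. Zhang, On the K\"ahler-Ricci flow on projective manifolds of general type, Chinese Ann. Math. Ser. B {\bf 27} (2006), 179-192.
\item[{[TW]}] V. Tosatti and B. Weinkove, The Chern-Ricci flow on complex surfaces, Compos. Math. {\bf 149} (2013), 2101-2138.
\end{description}

\end{document}
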